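\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\dee}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ubar}{\overline{u}}
\newcommand{\gbar}{\overline{g}}
\newcommand{\Jbar}{\overline{J}}
\newcommand{\Dbar}{\overline{D}}
\newcommand{\taubar}{{\overline{\tau}}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\norm}[1]{\left\| {#1} \right\|}
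\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A Linear Strichartz Bound for the DS II Equation]{A Linear Strichartz Bound for All Solutions of the Defocusing Davey-Stewartson II Equation in $L^2(\bbC)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the defocusing Davey-Stewartson II equation obey the $L^4$ Strichartz estimate of the linear problem, with an absolute constant, for $L^2$ data of any size. Up to the value of the constant, this bound is optimal at every mass. The proof extends the solution to complex time, where we find an exact, scale-invariant identity of interaction Morawetz type. It uses neither inverse scattering nor concentration-compactness.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we determine how the scattering norm grows with the size of the data for the defocusing Davey-Stewartson II (DS II) equation
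\begin{align}
\label{DSII}
iu_t+2(\dee^2+\dbar^2)u+(g+\gbar)u&=0,\\
\nonumber
\dbar g+\dee\left(|u|^2\right)&=0.
\end{align}
The space variable is $z=x_1+ix_2$, and $\dee=\frac12(\dee_1-i\dee_2)$, $\dbar=\frac12(\dee_1+i\dee_2)$.

Equation \eqref{DSII} is an integrable model for wave packets in shallow water. It is mass-critical: its scaling preserves both the $L^2$ norm of the data and the space-time $L^4$ norm of the solution. The latter norm controls continuation, regularity, stability and scattering. Perry \cite{Perry} proved global well-posedness in the weighted space $H^{1,1}(\bbC)$. Nachman, Regev and Tataru \cite{NRT} reached $L^2(\bbC)$, and showed that the $L^4$ norm is bounded by some function of $\norm{u_0}_2$. We will show that the best such function grows linearly.

For a precise statement, let $\Box=2(\dee^2+\dbar^2)=\dee_1^2-\dee_2^2$ and $S(t)=e^{it\Box}$. Then $g+\gbar=L|u|^2$, where $L$ is the Fourier multiplier with symbol $-2(\xi_1^2-\xi_2^2)/|\xi|^2$. By a solution on an interval $I\ni0$ we mean a function in $C(I,L^2(\bbC))\cap L^4_{\mathrm{loc}}(I,L^4(\bbC))$ with
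\begin{equation}
\label{DSII.int}
u(t)=S(t)u_0+i\int_0^tS(t-t')\left(uL|u|^2\right)(t')\,dt'.
\end{equation}
Each $u_0\in L^2(\bbC)$ has a unique solution on a maximal interval $I(u_0)$ \cite{GS}. Put
\[
N(\mu)=\sup_{\norm{u_0}_2\leq\mu}\norm{u}_{L^4(I(u_0)\times\bbC)},\qquad
C_{\mathrm{lin}}=\sup_{\norm{v_0}_2\leq1}\norm{S(t)v_0}_{L^4(\bbR\times\bbC)}.
\]

\begin{theorem}
\label{thm:main}
There is an absolute constant $C_0$ such that, for every $u_0\in L^2(\bbC)$, the solution of \eqref{DSII} is global, scatters in $L^2(\bbC)$ as $t\to\pm\infty$, and satisfies
\begin{equation}
\label{main}
\norm{u}_{L^4(\bbR\times\bbC)}\leq C_0\norm{u_0}_2.
\end{equation}
Moreover, $C_{\mathrm{lin}}\,\mu\leq N(\mu)\leq C_0\,\mu$ for every $\mu>0$.
\end{theorem}

Global existence and scattering are due to \cite{NRT}, and our argument gives an independent proof of them. The new assertions are \eqref{main} and its optimality.

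We use only one consequence of integrability: the flow \eqref{DSII} commutes with its rotation by the angle $\pi/4$. Let $s$ be the time variable of the rotated flow, and let $\tau=t+is$. Together the two flows form the system
\begin{equation}
\label{DSC}
i\dee_\tau u+2\dee^2u+gu=0,\qquad i\dee_\taubar u+2\dbar^2u+\gbar u=0,
\end{equation}
with $g$ as in \eqref{DSII}. The sum of these equations is \eqref{DSII}. No holomorphic dependence on $\tau$ is implied. We call $u$ a \emph{complete solution} if $\tau\mapsto u(\tau)$ is a smooth map from $\bbC$ to the Schwartz space $\calS(\bbC)$ which solves \eqref{DSC} and satisfies
\begin{equation}
\label{complete}
\norm{zu(\tau)}_2=O(|\tau|),\qquad\norm{u(\tau)}_\infty=O(|\tau|^{-1})\qquad\text{as }|\tau|\to\infty.
\end{equation}

\begin{proposition}
\label{prop:extend}
Suppose that $N(\mu)<\infty$. For each $u_0\in\calS(\bbC)$ with $\norm{u_0}_2\leq\mu$ there is a complete solution with $u(0)=u_0$.
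\end{proposition}

The logarithmic energy of the density $|u(\tau)|^2$ turns out to be a subharmonic function of $\tau$. Computing its total Riesz mass gives the following identity, in which $dA$ is Lebesgue measure on $\bbC$.

\begin{theorem}
\label{thm:identity}
Every complete solution satisfies
\begin{equation}
\label{identity}
\int_\bbC\int_\bbC\left(\left|\nabla_z|u|^2\right|^2+|u|^6\right)dA(z)\,dA(\tau)=\frac14\norm{u(0)}_2^4.
\end{equation}
\end{theorem}

The real axis is a null set in the $\tau$-plane. Nevertheless, the two terms in \eqref{identity} control the solution there.

\begin{theorem}
\label{thm:trace}
There is an absolute constant $C_1$ such that every complete solution satisfies
\begin{equation}
\label{trace}
\left|\int_\bbR\norm{u(t)}_4^4dt-2\int_\bbC\norm{\nabla e^{|s|\Delta}|u(\tau)|^2}_2^2dA(\tau)\right|
\leq C_1\int_\bbC\norm{u(\tau)}_6^6\,dA(\tau).
\end{equation}
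\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}, given Proposition \ref{prop:extend} and Theorems \ref{thm:identity} and \ref{thm:trace}]
Define $C_0$ by $4C_0^4=\max(2,C_1)$, and suppose that $N(\mu)<\infty$. The heat semigroup is a contraction on $L^2$, so the three results together give \eqref{main} for all Schwartz data of norm at most $\mu$. Any datum of norm at most $\mu+\eps$ has distance at most $\eps$ from this set of data. By the stability estimate of Lemma \ref{lemma:pert}(ii),
\begin{equation}
\label{step}
N(\mu+\eps)\leq C_0\mu+K(C_0\mu)\,\eps\qquad\text{for }0\leq\eps<1/K(C_0\mu),
\end{equation}
where $K$ is the increasing function defined in that lemma.

By the small data theory, $N(\mu)$ is finite for some $\mu>0$. The step size allowed in \eqref{step} is bounded below for $\mu$ in a bounded set, so $N$ is finite everywhere. Taking $\eps=0$ gives $N(\mu)\leq C_0\mu$, which is \eqref{main}. Global existence and scattering follow from Lemma \ref{lemma:pert}(i). The lower bound for $N$ is Lemma \ref{lemma:lower}.
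\end{proof}

\begin{remark}
Since $N$ is finite, \eqref{identity} holds for all Schwartz data. If $u_0\in\calS(\bbC)$ is radial, the inner integral depends only on $|\tau|$ by \eqref{rotate}, and we obtain an exact identity in real time:
\[
\int_0^\infty t\int_\bbC\left(\left|\nabla|u|^2\right|^2+|u|^6\right)dA(z)\,dt=\frac1{8\pi}\norm{u_0}_2^4 .
\]
\end{remark}

\begin{remark}
Let $\calR$ and $\calI$ be the direct and inverse scattering maps of \cite{Perry}. It is shown there that they are mutually inverse bijections of $H^{1,1}(\bbC)$, that they preserve the $L^2$ norm, and that $u(t)=\calI\big(e^{4it\Real k^2}\calR u_0\big)$. Thus \eqref{main} says that
\[
\norm{\calI\big(e^{4it\Real k^2}r\big)}_{L^4(\bbR\times\bbC)}\leq C_0\norm{r}_2 ,\qquad r\in H^{1,1}(\bbC).
\]
This is Strichartz's restriction theorem for the hyperbolic paraboloid, with the nonlinear Fourier transform in place of the linear one and a constant independent of the amplitude.
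\end{remark}

\begin{remark}
For the linear equation, our proofs give \eqref{identity} and \eqref{trace} with the sextic terms omitted, so $C_{\mathrm{lin}}^4\leq1/2$. Gaussians show that $C_{\mathrm{lin}}^4\geq1/4$. The constant $C_0$ can be computed from the proof, but we do not know its best value. The method needs the second flow, and so does not apply to non-integrable equations such as $iu_t+\Box u=|u|^2u$.
\end{remark}

Earlier results for large solutions of \eqref{DSII} rest on the $\dbar$-method. Beals and Coifman \cite{BC} treated Schwartz data, and Sung \cite{Sung} and Perry \cite{Perry} treated larger classes. Brown \cite{Brown} constructed the scattering map for small $L^2$ data. Nachman, Regev and Tataru \cite{NRT} bound $|u|$ pointwise by $C(\norm{u_0}_2)$ times the maximal function of a linear wave. Their constant comes from a concentration-compactness argument, and they give no estimate for it. The same is true of Dodson's bound \cite{Dodson} for the defocusing cubic Schr\"odinger equation in the plane. We know of no earlier result that identifies the order of growth of the scattering norm, for general data, for a defocusing mass-critical Schr\"odinger equation.

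Interaction Morawetz estimates originate with Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. The closest relative of \eqref{identity} is the one-dimensional identity of Planchon and Vega \cite{PV} and of Colliander, Grillakis and Tzirakis \cite{CGT}. It uses the weight $|x|$, and its boundary terms involve the momentum. In complex time a subharmonic weight can replace a convex one. This allows the weight $\log|z|$, for which the boundary term involves the mass alone. For linear waves the resulting formula is equivalent to Moyal's identity for the ambiguity function. The commutation of the two flows is part of the classical theory of the DS hierarchy; see for example \cite{Konopelchenko}. Fokas \cite{Fokas} has studied a different DS system with complex time, and Killip and Vi\c{s}an \cite{KV} have used commuting flows, in another way, to prove well-posedness for KdV.

The paper is arranged as follows. In \S\ref{sec:prelim} we collect the perturbation theory for \eqref{DSII} and state a multilinear estimate. We prove Proposition \ref{prop:extend} in \S\ref{sec:complex}, Theorem \ref{thm:identity} in \S\ref{sec:log}, and Theorem \ref{thm:trace} and the lower bound in \S\ref{sec:real}. Appendix \ref{sec:multi} proves the multilinear estimate by a weighted form of the telescoping method of Kova\v{c} \cite{Kovac} and Durcik \cite{Durcik}.

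\section{Preliminaries}
\label{sec:prelim}

\emph{Notation}.
We write $\rho=|u|^2$, and $\norm{\,\cdot\,}_p$ for the norm of $L^p(\bbC)$. The operators $\nabla$ and $\Delta$ act in $z$ unless otherwise indicated. We normalize the Fourier transform by $f(z)=\int\widehat f(\xi)e^{iz\cdot\xi}\,dA(\xi)$, where $z\cdot\xi$ is the Euclidean inner product. Products without a dot, such as $\xi^2$, are products of complex numbers.

\emph{The Cauchy and Beurling Transforms}.
Let $P$ be convolution with $1/(\pi z)$, so that $\dbar Pf=P\dbar f=f$ for $f\in\calS(\bbC)$. The Beurling transform $\calB$ is the multiplier with symbol $\overline\xi/\xi$. It satisfies $\calB\dbar=\dee$ and is bounded on $L^p(\bbC)$ for $1<p<\infty$; see \cite[Chapter 4]{AIM}. In \eqref{DSII} and \eqref{DSC} we take $g=-\calB\rho$. If $u\in\calS(\bbC)$, then $g$ and all its derivatives are bounded, so $gu\in\calS(\bbC)$. Moreover,
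\begin{equation}
\label{gu}
\norm{gu}_2\leq\norm{g}_3\norm{u}_6\leq C\norm{u}_6^3.
\end{equation}

\emph{Perturbation Theory}.
Let $\norm{w}_{X_I}=\norm{w}_{L^\infty(I,L^2)}+\norm{w}_{L^4(I\times\bbC)}$. For $t_0\in I$ we have the Strichartz estimate \cite{GS}
\begin{equation}
\label{strichartz}
\norm{w}_{X_I}\leq C\norm{w(t_0)}_2+C\norm{(i\dee_t+\Box)w}_{L^{4/3}(I\times\bbC)}.
\end{equation}
H\"older's inequality and Plancherel's theorem give the space-time bound
\begin{equation}
\label{trilinear}
\norm{u_1L(u_2\overline{u_3})}_{L^{4/3}}\leq2\norm{u_1}_{L^4}\norm{u_2}_{L^4}\norm{u_3}_{L^4}.
\end{equation}
The next lemma is a standard consequence. It holds, with the same constants, when $L$ is replaced by any multiplier whose symbol is real, even, and bounded by $2$.

\begin{lemma}
\label{lemma:pert}
(i) Solutions of \eqref{DSII.int} conserve the $L^2$ norm, and $N(\mu)<\infty$ for small $\mu$. A maximal solution with finite $L^4$ norm is global, and $S(-t)u(t)$ converges in $L^2$ as $t\to\pm\infty$.

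(ii) Let $K(\beta)=\exp(C(1+\beta^4))$ with $C$ a large absolute constant. Suppose that $0\in I$, that $v\in C(I,L^2)$ has $\norm{v}_{L^4(I\times\bbC)}\leq\beta$, and that
\[
\eps:=\norm{v(0)-u_0}_2+\norm{iv_t+\Box v+vL|v|^2}_{L^{4/3}(I\times\bbC)}\leq1/K(\beta).
\]
Then the solution with data $u_0$ exists on $I$, and $\norm{u-v}_{X_I}\leq K(\beta)\eps$.

(iii) If $u$ ranges over a family of global solutions with bounded $L^4$ norms and with data in a bounded subset of $\calS(\bbC)$, then the functions $S(-t)u(t)$, $t\in\bbR$, form a bounded subset of $\calS(\bbC)$.
\end{lemma}

\begin{proof}
Part (i) is the $L^2$ theory of \cite{GS}, a contraction argument based on \eqref{strichartz} and \eqref{trilinear}.

For (ii), fix a small absolute $\eta>0$ and divide $I$ into $O(1+\beta^4)$ intervals $I_j$ on which $\norm{v}_{L^4}\leq\eta$. Let $t_j$ be the point of $I_j$ nearest to $0$. The difference $w=u-v$ satisfies
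\[
\norm{w}_{X_{I_j}}\leq C(\norm{w(t_j)}_2+\eps)+C\big(\eta^2+\norm{w}_{X_{I_j}}^2\big)\norm{w}_{X_{I_j}},
\]
and likewise on subintervals containing $t_j$. By continuity, $\norm{w}_{X_{I_j}}\leq2C(\norm{w(t_j)}_2+\eps)$ as long as the right side is at most $\eta$. Iterating over $j$ and using (i) proves (ii).

For (iii), let $\Gamma$ be one of the operators $\dee_1$, $\dee_2$, $x_1+2it\dee_1$, $x_2-2it\dee_2$. These are the conjugates of $\dee_j$ and $x_j$ by $S(t)$, so they commute with $i\dee_t+\Box$. They also obey the product rule
\[
\Gamma\left[u_1L(u_2\overline{u_3})\right]=(\Gamma u_1)L(u_2\overline{u_3})+u_1L\left((\Gamma u_2)\overline{u_3}\right)\pm u_1L\left(u_2\overline{\Gamma u_3}\right).
\]
Divide $\bbR$ into intervals $I_j$ on which $\norm{u}_{L^4}\leq\eta$. Let $Z_n$ be the largest $X_{I_j}$ norm of a product of at most $n$ such operators applied to $u$, and let $Z_n^0$ be the largest of the corresponding $L^2$ norms at $t_j$. Then $Z_n\leq CZ_n^0+C\eta^2Z_n+C_nZ_{n-1}^3$. The same estimate for the Picard iterates shows that $Z_n$ is finite. Induction on $n$ and $j$ gives (iii).
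\end{proof}

\emph{Quadrilinear Forms}.
For a measurable symbol $m$ on $\bbC^2$ of polynomial growth and $f_1,\dots,f_4\in\calS(\bbC)$, define
\[
\Lambda[m](f_1,f_2,f_3,f_4)=(2\pi)^2\int_{\bbC^3}m(a,b)\,\widehat f_1(\xi)\,\overline{\widehat f_2(\xi+a)}\,\widehat f_3(\xi+a+b)\,\overline{\widehat f_4(\xi+b)},
\]
the integral being over $(\xi,a,b)$. Write $\Lambda[m](u)$ for $\Lambda[m](u,u,u,u)$. If $m$ depends only on $a$, then
\begin{equation}
\label{Lambda.a}
\Lambda[m](u)=(2\pi)^2\int m(a)|\widehat\rho(a)|^2\,dA(a).
\end{equation}
In particular $\Lambda[1](u)=\norm{u}_4^4$. The value of $\Lambda[m](u)$ does not change when the two arguments of $m$ are exchanged, and therefore
\begin{equation}
\label{exchange}
\Lambda\left[\frac{2|a|^2}{|a|^2+|b|^2}\right](u)=\norm{u}_4^4.
\end{equation}
The following estimate is proved in Appendix \ref{sec:multi}.

\begin{proposition}
\label{prop:multi}
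Let $Q(a,b)$ be $|a|^2$ or one of the products $a_jb_l$ of real coordinates. Let $\lambda\geq0$ and
\[
m(a,b)=\frac{Q(a,b)}{|a|^2+|b|^2}\,e^{-\lambda|a|^2}.
\]
Then, with an absolute constant $C$ and for each $k\in\{1,2,3,4\}$,
\[
|\Lambda[m](f_1,f_2,f_3,f_4)|\leq C\norm{f_k}_2\prod_{i\neq k}\norm{f_i}_6 .
\]
\end{proposition}

\section{Evolution in Complex Time}
\label{sec:complex}

In this section we derive the local conservation laws for \eqref{DSC} and prove Proposition \ref{prop:extend}. For $|\theta|=1$, consider the polynomial vector field
\[
V_\theta(u)=i\theta\,(2\dee^2+g)u+i\overline\theta\,(2\dbar^2+\gbar)u
\]
on $\calS(\bbC)$. Equation \eqref{DSII} is $\dee_tu=V_1(u)$. The system \eqref{DSC} is the pair of equations $\dee_tu=V_1(u)$, $\dee_su=V_i(u)$.

Let $(O_\alpha f)(z)=f(e^{i\alpha}z)$. We have $\dee O_\alpha=e^{i\alpha}O_\alpha\dee$ and $\calB O_\alpha=e^{2i\alpha}O_\alpha\calB$, so
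\begin{equation}
\label{rotate}
V_1(O_\alpha u)=O_\alpha V_\theta(u),\qquad\theta=e^{2i\alpha}.
\end{equation}
Thus each $V_\theta$ generates a rotated copy of the DS II flow. In particular, $\norm{u(\tau)}_2$ is constant for a complete solution.

For an expression $F$ that is polynomial in $u$ and $\ubar$, let $D_\theta F$ be the derivative of $F(u+\eps V_\theta(u))$ with respect to the real parameter $\eps$ at $\eps=0$. Put $D=\frac12(D_1-iD_i)$ and $\Dbar=\frac12(D_1+iD_i)$. These operators obey the product rule, commute with $\dee$, $\dbar$ and $\calB$, and satisfy $\Dbar\,\overline F=\overline{DF}$. Along a solution of \eqref{DSC} they act as $\dee_\tau$ and $\dee_\taubar$. By definition,
\begin{equation}
\label{Du}
\begin{aligned}
Du&=i(2\dee^2+g)u,&\qquad D\ubar&=-i(2\dee^2+g)\ubar,\\
\Dbar u&=i(2\dbar^2+\gbar)u,&\Dbar\ubar&=-i(2\dbar^2+\gbar)\ubar.
\end{aligned}
\end{equation}

\begin{lemma}
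\label{lemma:laws}
Let $J=2i(\ubar\,\dee u-u\,\dee\ubar)$ and $E=4|\nabla u|^2-\Delta\rho+2\rho^2$. Then
\begin{equation}
\label{laws}
D\rho=\dee J,\qquad\Dbar\rho=\dbar\,\Jbar,\qquad\Dbar J=\dbar E,
\end{equation}
and
\begin{equation}
\label{det}
\int\left(\rho E-|J|^2\right)dA=2\int\left(|\nabla\rho|^2+\rho^3\right)dA.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Du}, $D\rho=2i(\ubar\,\dee^2u-u\,\dee^2\ubar)=\dee J$. The second identity is the complex conjugate of the first. The terms of $\Dbar J$ that do not contain $\gbar$ are
\begin{align*}
&4\left(\dbar^2\ubar\,\dee u-\ubar\,\dee\dbar^2u+\dbar^2u\,\dee\ubar-u\,\dee\dbar^2\ubar\right)\\
&\qquad=4\dbar\left(\dbar\ubar\,\dee u-\ubar\,\dee\dbar u+\dbar u\,\dee\ubar-u\,\dee\dbar\ubar\right)\\
&\qquad=4\dbar\left(2|\dee u|^2+2|\dbar u|^2-\dee\dbar\rho\right)
=\dbar\left(4|\nabla u|^2-\Delta\rho\right).
\end{align*}
The remaining terms add up to $-4\rho\,\dee\gbar$. Since $\dee\gbar=-\dbar\rho$, this equals $2\dbar(\rho^2)$, and \eqref{laws} follows.

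Next, write $\ubar\nabla u=\frac12\nabla\rho+ip$ with $p$ a real vector. Then $J=-2(p_1-ip_2)$, so that $|J|^2=4\rho|\nabla u|^2-|\nabla\rho|^2$. Hence
\[
\rho E-|J|^2=|\nabla\rho|^2-\rho\Delta\rho+2\rho^3,
\]
and integration by parts gives \eqref{det}.
\end{proof}

The nonlocal potential has disappeared from \eqref{laws}. This happens for the mixed derivative $\Dbar D\rho$, but not for the second derivative of $\rho$ in real time.

\begin{lemma}
\label{lemma:commute}
On $\calS(\bbC)$ we have $D_1V_i=D_iV_1$.
\end{lemma}

\begin{proof}
Since $D_\theta u=V_\theta(u)$, the claim is that $\Dbar Du=D\Dbar u$. By \eqref{Du},
\[
\Dbar Du-D\Dbar u=-\big[2\dee^2+g,\,2\dbar^2+\gbar\big]u+i\left(\Dbar g-D\gbar\right)u.
\]
Using $\dbar g=-\dee\rho$ and $\dee\gbar=-\dbar\rho$, we find
\[
\big[2\dee^2+g,\,2\dbar^2+\gbar\big]u=4\left(\dee\rho\,\dbar u-\dbar\rho\,\dee u\right)=4\left(|\dbar u|^2-|\dee u|^2\right)u.
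\]
By \eqref{laws}, $\Dbar g=-\calB\dbar\,\Jbar=-\dee\Jbar$, and so $D\gbar=-\dbar J$. Hence
\[
\Dbar g-D\gbar=2i\Imag\left(\dbar J\right)=4i\left(|\dee u|^2-|\dbar u|^2\right).
\]
The two contributions cancel.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:extend}]
By \eqref{rotate} and Lemma \ref{lemma:pert}, each $V_\theta$ generates a global flow on the Schwartz functions of norm at most $\mu$. Define $u(t+is)$ by following $V_i$ from $u_0$ for time $s$, and then $V_1$ for time $t$. By Lemma \ref{lemma:pert}(iii), $u$ maps bounded subsets of $\bbC$ to bounded subsets of $\calS(\bbC)$. By construction, $\dee_tu=V_1(u)$.

To obtain the equation in $s$, fix $s$ and let $v(t)=u(t+is)+\eps V_i(u(t+is))$. Lemma \ref{lemma:commute} gives
\[
\dee_tv-V_1(v)=\eps\,(D_1V_i-D_iV_1)(u)+O(\eps^2)=O(\eps^2)
\]
in $\calS(\bbC)$, uniformly for bounded $t$. Also $v(0)=u(is+i\eps)+O(\eps^2)$. By Lemma \ref{lemma:pert}(ii), $u(t+is+i\eps)=v(t)+O(\eps^2)$ in $L^2$. Thus $\dee_su=V_i(u)$ in $L^2$.

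It follows that $u$ is locally Lipschitz with values in $L^2$. Bounded subsets of $\calS(\bbC)$ are relatively compact, so $u$ is continuous with values in $\calS(\bbC)$. The two equations, in integrated form, now show that $u$ is smooth with values in $\calS(\bbC)$.

Finally, let $\theta=e^{2i\alpha}$. The curve $r\mapsto u(r\theta)$ is an integral curve of $V_\theta$, so $O_\alpha u(r\theta)$ solves \eqref{DSII} with data $O_\alpha u_0$. By Lemma \ref{lemma:pert}(iii), $O_\alpha u(r\theta)=S(r)f$, where $f$ stays in a bounded subset of $\calS(\bbC)$ as $r>0$ and $\alpha$ vary. The linear estimates $\norm{zS(r)f}_2\leq\norm{zf}_2+2r\norm{\nabla f}_2$ and $\norm{S(r)f}_\infty\leq(4\pi r)^{-1}\norm{f}_1$ give \eqref{complete}.
\end{proof}

\section{The Logarithmic Energy}
\label{sec:log}

In this section we prove Theorem \ref{thm:identity}. Let $u$ be a complete solution, let $M=\norm{u(0)}_2^2$, and set
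\[
W(\tau)=\iint\log|z-w|\,\rho(z,\tau)\rho(w,\tau)\,dA(z)\,dA(w).
\]
This is a smooth function of $\tau$, since the kernel defines a continuous bilinear form on $\calS(\bbC)$.

\begin{lemma}
\label{lemma:subharmonic}
We have $\displaystyle\Delta_\tau W=8\pi\int\left(|\nabla\rho|^2+\rho^3\right)dA(z)$.
\end{lemma}

\begin{proof}
From \eqref{laws}, the symmetry of the kernel, and $\dee\log|z|=1/(2z)$, we get
\[
\dee_\tau W=2\iint\log|z-w|\,\dee J(z)\,\rho(w)\,dA(z)\,dA(w)=-\pi\int J\,P\rho\,dA.
\]
Applying \eqref{laws} again,
\[
\dee_\taubar\dee_\tau W=-\pi\int\left(\dbar E\,P\rho+J\,P\dbar\,\Jbar\right)dA=\pi\int\left(\rho E-|J|^2\right)dA.
\]
Now use \eqref{det} and $\Delta_\tau=4\dee_\taubar\dee_\tau$.
\end{proof}

\begin{lemma}
\label{lemma:growth}
As $|\tau|\to\infty$, we have $W(\tau)=M^2\log|\tau|+O(1)$.
\end{lemma}

\begin{proof}
The difference $W(\tau)-M^2\log|\tau|$ is the integral of $\log(|z-w|/|\tau|)$ against $\rho(z)\rho(w)$. Since $\log x\leq x$, it is at most $2M^{3/2}\norm{zu(\tau)}_2/|\tau|$. It is at least
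\[
-M\norm{\rho(\tau)}_\infty\int_{|z|<|\tau|}\log\frac{|\tau|}{|z|}\,dA(z)=-\frac\pi2M|\tau|^2\norm{u(\tau)}_\infty^2.
\]
Both quantities are bounded, by \eqref{complete}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:identity}]
Let $W_0(R)$ be the mean of $W$ over the circle $|\tau|=R$. By Green's formula and Lemma \ref{lemma:subharmonic},
\[
RW_0'(R)=4\int_{|\tau|<R}\int\left(|\nabla\rho|^2+\rho^3\right)dA(z)\,dA(\tau).
\]
As $R\to\infty$, the right side increases to a limit in $[0,\infty]$. This is then also the limit of $W_0(R)/\log R$, which equals $M^2$ by Lemma \ref{lemma:growth}.
\end{proof}

\section{Estimates in Real Time}
\label{sec:real}

In this section we prove Theorem \ref{thm:trace} and the lower bound in Theorem \ref{thm:main}. We first construct a vector field in the $\tau$-plane whose normal component jumps by $\norm{u}_4^4$ across the real axis, and whose divergence elsewhere is controlled by the integrand in \eqref{identity}.

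Define real functions $\omega_1,\omega_2$ on $\bbC^2$ by $\omega_1+i\omega_2=2ab$. For $s\neq0$, let
\[
m_1=\frac{-i\omega_1}{2(|a|^2+|b|^2)}\,e^{-2|s||a|^2},\qquad
m_2=\frac{2\sgn(s)|a|^2-i\omega_2}{2(|a|^2+|b|^2)}\,e^{-2|s||a|^2}.
\]
Proposition \ref{prop:multi} applies to both symbols, uniformly in $s$. Given a complete solution $u$, put $F_j(\tau)=\Lambda[m_j](u(\tau))$. These functions are smooth up to the boundary in each of the half-planes $\pm s>0$, and
\begin{equation}
\label{F.bound}
|F_1(\tau)|+|F_2(\tau)|\leq C\norm{u(0)}_2\norm{u(\tau)}_6^3.
\end{equation}

\begin{lemma}
\label{lemma:div}
We have $F_2(t+i0)-F_2(t-i0)=\norm{u(t)}_4^4$. For $s\neq0$,
\[
\dee_tF_1+\dee_sF_2=-2\norm{\nabla e^{|s|\Delta}\rho}_2^2+\calE,\qquad|\calE(\tau)|\leq C_1\norm{u(\tau)}_6^6,
\]
where $C_1$ is an absolute constant.
\end{lemma}

\begin{proof}
The jump of $m_2$ at $s=0$ is $2|a|^2/(|a|^2+|b|^2)$, so the first assertion is \eqref{exchange}.

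Let $U_1=2\Real g$ and $U_2=-2\Imag g$. In Fourier variables, \eqref{DSC} reads
\[
\dee_t\widehat u=-i\Real(\xi^2)\,\widehat u+i\,\widehat{U_1u},\qquad
\dee_s\widehat u=-i\Imag(\xi^2)\,\widehat u+i\,\widehat{U_2u}.
\]
Since $\xi^2-(\xi+a)^2+(\xi+a+b)^2-(\xi+b)^2=2ab$, we obtain
\[
\dee_tF_1+\dee_sF_2=\Lambda\left[-i\omega_1m_1+(\dee_s-i\omega_2)m_2\right](u)+\calE.
\]
Here $\calE$ is the sum of the eight terms obtained from $\Lambda[m_j](u,u,u,u)$, $j=1,2$, by replacing one argument with $iU_ju$. In each of them we apply Proposition \ref{prop:multi}, putting that argument in $L^2$. By \eqref{gu}, this gives $|\calE|\leq C_1\norm{u}_6^6$.

Finally, $\omega_1^2+\omega_2^2=4|a|^2|b|^2$, so
\[
-i\omega_1m_1+(\dee_s-i\omega_2)m_2
=-\frac{\omega_1^2+4|a|^4+\omega_2^2}{2(|a|^2+|b|^2)}\,e^{-2|s||a|^2}
=-2|a|^2e^{-2|s||a|^2}.
\]
By \eqref{Lambda.a}, the form with this symbol equals $-2\norm{\nabla e^{|s|\Delta}\rho}_2^2$.
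\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
Let $\chi\in C_0^\infty(\bbC)$ be radial and nonincreasing, with $\chi=1$ on the unit disc. Put $\chi_R(\tau)=\chi(\tau/R)$. Multiply the identity of Lemma \ref{lemma:div} by $\chi_R$ and integrate by parts in each half-plane. The result is
\begin{align*}
\int_\bbR\chi_R(t)\norm{u(t)}_4^4\,dt
&=\int_\bbC\chi_R\left(2\norm{\nabla e^{|s|\Delta}\rho}_2^2-\calE\right)dA(\tau)\\
&\quad-\int_\bbC\left(F_1\dee_t\chi_R+F_2\dee_s\chi_R\right)dA(\tau).
\end{align*}
The $L^2$ norm of $\nabla_\tau\chi_R$ does not depend on $R$. By \eqref{F.bound} and the Cauchy-Schwarz inequality, the last integral is bounded by
\[
C\norm{u(0)}_2\left(\int_{|\tau|\geq R}\norm{u(\tau)}_6^6\,dA(\tau)\right)^{1/2},
\]
which tends to zero as $R\to\infty$ by Theorem \ref{thm:identity}. The same theorem allows us to use dominated convergence in the first integral on the right. On the left we use monotone convergence. This proves \eqref{trace}.
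\end{proof}

For the lower bound we use hyperbolic rotations, which preserve the linear equation and weaken the nonlinearity.

\begin{lemma}
\label{lemma:lower}
For every $\mu>0$ we have $N(\mu)\geq C_{\mathrm{lin}}\,\mu$.
\end{lemma}

\begin{proof}
Let $T_n$ be the linear map of the plane that multiplies $x_1+x_2$ by $n$ and $x_1-x_2$ by $1/n$. Composition with $T_n$ preserves every $L^p$ norm and commutes with $\Box$. A function $u$ solves \eqref{DSII.int} if and only if $u\circ T_n$ solves the same equation with $L$ replaced by the multiplier $L_n$ with symbol
\[
-2(\xi_1^2-\xi_2^2)\big/|T_n^{-1}\xi|^2.
\]
These symbols are real, even, bounded by $2$, and tend to zero almost everywhere as $n\to\infty$.

Let $\norm{v_0}_2=\mu$ and $v(t)=S(t)v_0$. By Plancherel's theorem and dominated convergence,
\[
\norm{vL_n|v|^2}_{L^{4/3}(\bbR\times\bbC)}\leq\norm{v}_{L^4(\bbR\times\bbC)}\norm{L_n|v|^2}_{L^2(\bbR\times\bbC)}\to0.
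\]
By Lemma \ref{lemma:pert}(ii), the solutions $w_n$ of the modified equations with data $v_0$ converge to $v$ in $L^4(\bbR\times\bbC)$. Each $w_n\circ T_n^{-1}$ solves \eqref{DSII} with data of norm $\mu$. Hence $N(\mu)\geq\norm{v}_{L^4}$, and we take the supremum over $v_0$.
\end{proof}

\appendix

\section{A Multilinear Estimate}
\label{sec:multi}

In this appendix we prove Proposition \ref{prop:multi}. On the line, forms of this type are covered by the theorem of Muscalu, Tao and Thiele \cite{MTT}. Durcik \cite{Durcik} bounds a related entangled form when all exponents exceed $2$. We need the planar case with one exponent equal to $2$, so we give a proof. We follow the scheme of \cite{Kovac,Durcik}, which alternates telescoping identities with the Cauchy-Schwarz inequality. To localize it we use powers of a positive solution of the heat equation as weights.

\emph{Reductions}.
The function $e^{-\lambda|a|^2}$ is an average of the characters $e^{ih\cdot a}$. Multiplying $m$ by such a character amounts to translating $f_1$ and $f_2$. We may therefore take $\lambda=0$.

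Arrange the functions in an array by setting $f_{00}=f_1$, $f_{01}=\overline{f_2}$, $f_{11}=f_3$ and $f_{10}=\overline{f_4}$. Then
\begin{equation}
\label{array}
\Lambda[m]=(2\pi)^2\int_{\sum\xi_{ij}=0}m(\xi_{10}+\xi_{11},\,\xi_{01}+\xi_{11})\prod_{i,j}\widehat f_{ij}(\xi_{ij}).
\end{equation}
Exchanging the rows of the array replaces $a$ by $-a$, exchanging the columns replaces $b$ by $-b$, and transposing exchanges $a$ and $b$. So we may suppose that the function measured in $L^2$ is $f_{00}$. By multilinearity we may also suppose that the $f_{ij}$ are real, that $\norm{f_{00}}_2\leq1$, and that the other three have $L^6$ norm at most $1$. We must show that $|\Lambda[m]|\leq C$.

\emph{The Weight}.
Let $\gamma_r(z)=(2\pi r)^{-1}e^{-|z|^2/(2r)}$, so that $\dee_r\gamma_r=\frac12\Delta\gamma_r$. Define
\[
\Phi=\left(f_{00}^2+f_{01}^6+f_{10}^6+f_{11}^6+(1+|z|^2)^{-3}\right)^{2/3},\qquad H_r=\gamma_r*\Phi.
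\]
Assign the degree $d(f_{00})=3/4$ to the first entry and the degree $1/4$ to the others. Then $|f|\leq\Phi^{d(f)}$ for each entry $f$.

For $r$ in a bounded interval, $H_r$ is comparable to $(1+|z|^2)^{-2}$ and its derivatives are $O(H_r)$. The constants here depend on the $f_{ij}$, and we use these facts only to justify integration by parts. Differentiating $\int H_r^{3/2}$ in $r$ gives, for every $R\geq0$,
\begin{equation}
\label{H.energy}
\int H_R^{3/2}\,dA+\frac38\int_0^R\!\int H_r^{-1/2}|\nabla H_r|^2\,dA\,dr=\int\Phi^{3/2}\,dA\leq6.
\end{equation}

\emph{A Weighted Square Function}.
For two entries $f,f'$ of the array, possibly equal, put
\begin{align*}
p_r[f,f'](z;y,y')&=\left(\gamma_r*\left[f(\,\cdot+y)f'(\,\cdot+y')\right]\right)(z),\\
\Sigma_{r,r'}[f,f'](z)&=\iint\left|\nabla_zp_r[f,f'](z;y,y')\right|^2\gamma_{r'}(y)\gamma_{r'}(y')\,dA(y)\,dA(y').
\end{align*}

\begin{lemma}
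\label{lemma:square}
Given $\alpha,\beta>0$, there is a number $\kappa_0(\alpha,\beta)$ such that, for all $\kappa\geq\kappa_0$,
\[
\int_0^\infty\!\int H_{\kappa r}^{3/2-2d(f)-2d(f')}\,\Sigma_{\alpha r,\beta r}[f,f']\,dA\,dr\leq C(\alpha,\beta,\kappa).
\]
\end{lemma}

\begin{proof}
Write $H=H_{\kappa r}$, $d=2d(f)+2d(f')$ and $\nu=3/2-d$. Let $x,x',y,y'$ be independent random points, the first two with density $\gamma_{\alpha r}$ and the last two with density $\gamma_{\beta r}$. Set
\[
G(z,r)=\bbE\left[f(z+x+y)\,f'(z+x+y')\,f'(z+x'+y')\,f(z+x'+y)\right].
\]
This is a Schwartz function of $z$, uniformly for bounded $r$. Averaging first over $x,x'$, or first over $y,y'$, gives
\[
G=\bbE\left[p_{\alpha r}[f,f'](z;y,y')^2\right]
=\bbE\left[p_{\beta r}[f,f](z;x,x')\,p_{\beta r}[f',f'](z;x,x')\right].
\]
We use the first formula to differentiate in the variance $\alpha r$, and the second to differentiate in the variance $\beta r$. Since $\dee_rp_r=\frac12\Delta p_r$, we obtain
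\begin{equation}
\label{G.heat}
\dee_rG=\frac{\alpha+\beta}2\Delta G-\alpha Y_1-\beta Y_2,
\end{equation}
where
\[
Y_1=\Sigma_{\alpha r,\beta r}[f,f'],\qquad
Y_2=\bbE\left[\nabla p_{\beta r}[f,f](z;x,x')\cdot\nabla p_{\beta r}[f',f'](z;x,x')\right].
\]
The first formula also shows that $G\geq0$ and $|\nabla G|\leq2(GY_1)^{1/2}$.

Next we claim that
\begin{equation}
\label{G.size}
G\leq CH^d.
\end{equation}
The points $w_1=x+y$, $w_2=x+y'$, $w_3=x'+y'$, $w_4=x'+y$ satisfy $w_1+w_3=w_2+w_4$. The first three have a nondegenerate joint Gaussian density. It is at most $Cr^{-3}\prod_{j=1}^4e^{-c|w_j|^2/r}$ for some $c=c(\alpha,\beta)>0$. Let $\psi(w)=|f(z+w)|e^{-c|w|^2/r}$, and define $\psi'$ from $f'$ in the same way. By Young's inequality,
\[
G\leq Cr^{-3}\norm{\psi*\psi'}_2^2\leq Cr^{-3}\norm{\psi}_{4/3}^2\norm{\psi'}_{4/3}^2.
\]
If $\kappa\geq3/(8c)$, then
\[
r^{-3/4}\norm{\psi}_{4/3}\leq C\left(\gamma_{\kappa r}*\Phi^{4d(f)/3}\right)^{3/4}(z)\leq CH(z)^{d(f)}.
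\]
The last step is Jensen's inequality, valid because $4d(f)/3\leq1$. The same bound holds for $\psi'$, and \eqref{G.size} follows. We choose $\kappa_0$ large enough for both $(\alpha,\beta)$ and $(\beta,\alpha)$.

Now multiply \eqref{G.heat} by $H^\nu$, integrate over $\bbC\times(0,R)$, and use $\dee_rH=\frac\kappa2\Delta H$. After integration by parts,
\begin{align*}
\int_0^R\!\int H^\nu(\alpha Y_1+\beta Y_2)
&=-\left[\int H^\nu G\right]_{r=0}^{r=R}-\frac{\kappa\nu(\nu-1)}2\int_0^R\!\int GH^{\nu-2}|\nabla H|^2\\
&\quad-\frac{\alpha+\beta+\kappa}2\int_0^R\!\int\nabla(H^\nu)\cdot\nabla G.
\end{align*}
Since $\nu+d=3/2$, the first two terms on the right are bounded by \eqref{G.size} and \eqref{H.energy}. In the third term,
\[
|\nabla(H^\nu)\cdot\nabla G|\leq C\left(H^{-1/2}|\nabla H|^2\right)^{1/2}\left(H^\nu Y_1\right)^{1/2}.
\]
Hence the finite quantity $I_R=\int_0^R\!\int H^\nu Y_1$ satisfies
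\begin{equation}
\label{absorb}
\alpha I_R\leq C+CI_R^{1/2}-\beta\int_0^R\!\int H^\nu Y_2 .
\end{equation}

If $f$ and $f'$ are the same entry, then $Y_2\geq0$, and \eqref{absorb} bounds $I_R$ uniformly in $R$. In general,
\[
2H^\nu|Y_2|\leq H^{3/2-4d(f)}\,\Sigma_{\beta r,\alpha r}[f,f]+H^{3/2-4d(f')}\,\Sigma_{\beta r,\alpha r}[f',f'].
\]
The integral of the right side is bounded, by the case just treated with $\alpha$ and $\beta$ exchanged. So \eqref{absorb} again bounds $I_R$ uniformly in $R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:multi}]
Put $e_r=e^{-r(|a|^2+|b|^2)}$, $p^i_r=p_r[f_{i0},f_{i1}]$ and $\Sigma^i_{r,r'}=\Sigma_{r,r'}[f_{i0},f_{i1}]$. In Lemma \ref{lemma:square}, the exponent of the weight is $-1/2$ for $\Sigma^0$ and $1/2$ for $\Sigma^1$. Fix a large absolute constant $\kappa$. Taking Fourier transforms and comparing with \eqref{array}, we see that
\begin{align}
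\label{rep1}
\Lambda\left[|a|^2e_r\right]&=\int_{\bbC^3}\nabla p^0_r\cdot\nabla p^1_r\;\gamma_r(y)\gamma_r(y'),\\
\label{rep2}
\Lambda\left[|a|^2a_jb_le_r\right]&=-\int_{\bbC^3}\nabla p^0_r\cdot\dee_j\nabla p^1_r\;(\dee_l\gamma_r)(y)\gamma_r(y'),
\end{align}
where the integrals are over $(z,y,y')$.

If $Q=|a|^2$, then $m=\int_0^\infty|a|^2e_r\,dr$. By \eqref{rep1} and Lemma \ref{lemma:square},
\[
|\Lambda[m]|\leq\int_0^\infty\!\int\left(H_{\kappa r}^{-1/2}\,\Sigma^0_{r,r}+H_{\kappa r}^{1/2}\,\Sigma^1_{r,r}\right)dA\,dr\leq C.
\]

If $Q=a_jb_l$, then $m=\int_0^\infty r(|a|^2+|b|^2)a_jb_le_r\,dr$. Transposing the array fixes $f_{00}$, so it is enough to treat the part containing $|a|^2$. We have $\gamma_r\leq2\gamma_{2r}$ and $|\nabla\gamma_r|\leq Cr^{-1/2}\gamma_{2r}$. Since $\dee_j\nabla p^1_r=(\dee_j\gamma_{r/2})*\nabla p^1_{r/2}$, it follows that
\[
|\dee_j\nabla p^1_r|^2\leq Cr^{-1}\,\gamma_r*|\nabla p^1_{r/2}|^2.
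\]
Using these bounds in \eqref{rep2}, we get
\[
r\left|\Lambda\left[|a|^2a_jb_le_r\right]\right|
\leq C\int\left(H_{\kappa r}^{-1/2}\,\Sigma^0_{r,2r}+H_{\kappa r}^{1/2}\,\big(\gamma_r*\Sigma^1_{r/2,2r}\big)\right)dA.
\]
In the second term we move the convolution onto the weight, and note that $\gamma_r*H_{\kappa r}^{1/2}\leq H_{(\kappa+1)r}^{1/2}$ by Jensen's inequality. Lemma \ref{lemma:square} then bounds the integrals of both terms over $0<r<\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIM}
K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

\bibitem{BC}
R. Beals, R. R. Coifman, Linear spectral problems, nonlinear equations and the $\dbar$-method, \emph{Inverse Problems} \textbf{5} (1989), 87--130.

\bibitem{Brown}
R. M. Brown, Estimates for the scattering map associated with a two-dimensional first-order system, \emph{J. Nonlinear Sci.} \textbf{11} (2001), 459--471.

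\bibitem{CGT}
J. Colliander, M. Grillakis, N. Tzirakis, Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations, \emph{Comm. Pure Appl. Math.} \textbf{62} (2009), 920--968.

\bibitem{CKSTT}
J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\bbR^3$, \emph{Comm. Pure Appl. Math.} \textbf{57} (2004), 987--1014.

\bibitem{Dodson}
B. Dodson, Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$, \emph{Duke Math. J.} \textbf{165} (2016), 3435--3516.

\bibitem{Durcik}
P. Durcik, $L^p$ estimates for a singular entangled quadrilinear form, \emph{Trans. Amer. Math. Soc.} \textbf{369} (2017), 6935--6951; arXiv:1506.08150.

\bibitem{Fokas}
A. S. Fokas, Integrable nonlinear evolution partial differential equations in $4+2$ and $3+1$ dimensions, \emph{Phys. Rev. Lett.} \textbf{96} (2006), 190201.

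\bibitem{GS}
J.-M. Ghidaglia, J.-C. Saut, On the initial value problem for the Davey-Stewartson systems, \emph{Nonlinearity} \textbf{3} (1990), 475--506.

\bibitem{KV}
R. Killip, M. Vi\c{s}an, KdV is well-posed in $H^{-1}$, \emph{Ann. of Math.} \textbf{190} (2019), 249--305.

\bibitem{Konopelchenko}
B. G. Konopelchenko, Weierstrass representations for surfaces in 4D spaces and their integrable deformations via DS hierarchy, \emph{Ann. Global Anal. Geom.} \textbf{18} (2000), 61--74.

\bibitem{Kovac}
V. Kova\v{c}, Boundedness of the twisted paraproduct, \emph{Rev. Mat. Iberoam.} \textbf{28} (2012), 1143--1164.

\bibitem{MTT}
C. Muscalu, T. Tao, C. Thiele, Multi-linear operators given by singular multipliers, \emph{J. Amer. Math. Soc.} \textbf{15} (2002), 469--496.

\bibitem{NRT}
A. Nachman, I. Regev, D. Tataru, A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey-Stewartson equation and to the inverse boundary value problem of Calder\'on, \emph{Invent. Math.} \textbf{220} (2020), 395--451; arXiv:1708.04759.

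\bibitem{Perry}
P. A. Perry, Global well-posedness and long-time asymptotics for the defocussing Davey-Stewartson II equation in $H^{1,1}(\bbC)$, with an appendix by M. Christ, \emph{J. Spectr. Theory} \textbf{6} (2016), 429--481; arXiv:1110.5589.

\bibitem{PV}
F. Planchon, L. Vega, Bilinear virial identities and applications, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{42} (2009), 261--290.

\bibitem{Sung}
L.-Y. Sung, An inverse scattering transform for the Davey-Stewartson II equations, I, II, III, \emph{J. Math. Anal. Appl.} \textbf{183} (1994), 121--154, 289--325, 477--494.

\end{thebibliography}

\end{document}
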